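\documentclass[reqno,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\title{A Liouville theorem for the $Q'$-curvature and sharp Aubin-Onofri inequalities on the CR sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\divop}{div}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{exam}[lemma]{Example}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We classify the solutions of the constant $Q'$-curvature equation on the CR sphere of any dimension: each of them is the pull-back of the standard contact form by a CR automorphism. The same holds on the Heisenberg group for solutions with finite volume and non-negative Webster curvature near infinity. We also find the optimal uniqueness interval for the associated mean field equation. Finally, we show that the CR Beckner-Onofri inequality improves by the optimal factor $1/(K+1)$, without an additive constant, if the holomorphic moments up to order $K$ vanish. For $K=1$, this is the CR counterpart of the Chang-Yang conjecture.
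\end{abstract}

\section{Introduction}

A conformal metric of Gauss curvature one on the two-sphere differs from the round metric by a M\"obius transformation. This describes all solutions of Liouville's equation
\begin{equation*}
-\Delta w+1=e^{2w}\qquad\text{on }\Sph^2.
\end{equation*}
By Chen-Li \cite{CL}, no further solutions appear if one allows a single singular point of finite area. The solutions are the extremals of Onofri's inequality. Following Aubin \cite{Au}, Chang-Yang \cite{CY87} conjectured that the constant in this inequality can be halved when the centre of mass of $e^{2w}$ vanishes, and this was proved by Gui-Moradifam \cite{GM}.\\

For the $Q$-curvature in higher dimensions, the classification is due to Chang-Yang \cite{CY97}, Lin \cite{Lin}, Wei-Xu \cite{WX} and Martinazzi \cite{Ma}; see \cite{HMM,LLWY} for singular versions. On Euclidean space it has two steps. One first shows that the metric is \emph{normal} in the sense of Finn \cite{Fi} and Chang-Qing-Yang \cite{CQY}, that is, its conformal factor is the logarithmic potential of its curvature. One then applies the method of moving planes. Buzano-Nguyen \cite{BN1,BN2} extended the first step to singular points: if the scalar curvature is non-negative near such a point, the conformal factor is the potential plus a conical term, and all higher order singularities are excluded.\\

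In this article we study the CR version of these questions. Let $n\geq2$, let $B$ be the unit ball of $\CC^n$, and equip $S=\partial B$ with its standard contact form $\theta_0$ and its rotation invariant probability measure $\sigma$. We write $\ip xy=\sum x_j\bar y_j$. Let $\cH_k$ be the space of homogeneous holomorphic polynomials of degree $k$, which has dimension $d_k=\binom{n+k-1}{k}$. The $Q'$-curvature of Case-Yang \cite{CaY} and Hirachi \cite{Hi} is defined for the contact forms $\theta=e^w\theta_0$ with $w$ CR pluriharmonic. Normalised such that $Q'_{\theta_0}=1$, it transforms by
\begin{equation}\label{eq.trans}
e^{nw}Q'_\theta=1+P'w+P(w^2).
\end{equation}
Here $P$ is a formally self-adjoint differential operator which annihilates pluriharmonic functions. The operator $P'$ was discovered by Branson-Fontana-Morpurgo \cite{BFM}, see also \cite{Ta}. It is a polynomial in the sub-Laplacian and, in our normalisation,
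\begin{equation*}
P'\phi=kd_k\,\phi\qquad\text{for }\phi\in\cH_k\text{ or }\bar\phi\in\cH_k.
\end{equation*}
If $\tau$ denotes the orthogonal projection onto the pluriharmonic functions, the condition $Q'_\theta=1$ therefore implies
\begin{equation}\label{eq.main}
P'w+1=\tau(e^{nw}).
\end{equation}
This is the variational form of the constant $Q'$-curvature equation \cite{CHY}. It is the Euler-Lagrange equation of the Beckner-Onofri inequality of \cite{BFM},
\begin{equation}\label{eq.BFM}
\log\int_Se^{n(w-w_0)}\,d\sigma\leq\frac n2\int_SwP'w\,d\sigma,\qquad w_0:=\int_Sw\,d\sigma.
\end{equation}

The extremals of \eqref{eq.BFM} were determined in \cite{BFM}; see also Burbea \cite{Bu} and Frank-Lieb \cite{FL}. These arguments do not apply to general critical points, and the method of moving planes is not available because no reflection in a real hyperplane preserves the CR structure. For the second order CR Yamabe equation, the substitute is the divergence identity of Jerison-Lee \cite{JL}, which also underlies the Liouville theorems in \cite{CLMR,FV}. Equation \eqref{eq.main}, however, is non-local. To our knowledge, the classification of its solutions has remained open even on $\Sph^3$.\\

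We solve this problem in all dimensions, beginning with the compact case. Let $\cP$ be the closure in $L^1(\sigma)$ of the real parts of holomorphic polynomials. A \emph{solution} of \eqref{eq.main} is a function $w\in\cP$ with $e^{nw}\in L^1(\sigma)$ such that
\begin{equation}\label{eq.weak}
\int_S\big(wP'\phi+\phi-\phi\,e^{nw}\big)\,d\sigma=0
\end{equation}
for all holomorphic polynomials $\phi$.

\begin{thm}[Liouville theorem on the CR sphere]\label{thm.sphere}
The solutions of \eqref{eq.main} are exactly the functions
\begin{equation}\label{eq.bubble}
w^a(x)=\log\frac{1-|a|^2}{|1-\ip xa|^2},\qquad a\in B.
\end{equation}
\end{thm}

\begin{exam}\label{ex.bubble}
The forms $e^{w^a}\theta_0$ are the pull-backs of $\theta_0$ by CR automorphisms. Since $e^{nw^a}$ is the Poisson-Szeg\H{o} kernel, we have $\int\phi\,e^{nw^a}d\sigma=\phi(a)$. Expanding the logarithm gives $\int w^aP'\phi\,d\sigma=\phi(a)-\phi(0)$. Hence $w^a$ satisfies \eqref{eq.weak}.
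\end{exam}

The Cayley transform identifies the Heisenberg group with $S\setminus\{p\}$. Pluriharmonic test functions cannot vanish near $p$, so we only ask them to vanish to high order there.

\begin{defn}\label{def.sing}
Let $p\in S$, and let $w$ be pluriharmonic in $B$ and smooth on $\overline B\setminus\{p\}$, with $w,e^{nw}\in L^1(\sigma)$. We call $\theta=e^w\theta_0$ a \emph{finite volume solution on the Heisenberg group} $S\setminus\{p\}$ if, for some $m\geq1$, equation \eqref{eq.weak} holds for all holomorphic polynomials which vanish to order $m$ at $p$.
\end{defn}

Our main result is the following analogue of the theorems of Chen-Li and Lin.

\begin{thm}[Liouville theorem on the Heisenberg group]\label{thm.heis}
Let $\theta=e^w\theta_0$ be as in Definition \ref{def.sing} and suppose that its Webster scalar curvature is non-negative near $p$. Then $w=w^a$ for some $a\in B$.
\end{thm}

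\begin{rem}
Under the same volume and curvature assumptions, the theorem covers the pointwise equation $Q'_\theta=1$ on $S\setminus\{p\}$. Indeed, $w\in L^2$ by Lemma \ref{lemma.lower}. By \eqref{eq.trans}, the distribution $1+P'w+P(w^2)-e^{nw}$ is supported at $p$, so it annihilates all functions vanishing there to sufficiently high order.
\end{rem}

The proof also applies to the mean field equation
\begin{equation}\label{eq.mf}
P'w+\gamma=\gamma\,\tau(e^{nw}),\qquad\gamma>0,
\end{equation}
whose solutions are defined as for \eqref{eq.main}. They satisfy $\int e^{nw}d\sigma=1$. We call a non-negative function $\rho\in L^1(\sigma)$ \emph{$K$-balanced} if $\int\phi\rho\,d\sigma=0$ for all $\phi\in\cH_1\oplus\dots\oplus\cH_K$. This is no condition for $K=0$, and for $K=1$ it says that the centre of mass vanishes.

\begin{thm}[Uniqueness for the mean field equation]\label{thm.mf}
Let $K\geq1$.
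\begin{itemize}
\item[i)] If $0<\gamma\leq2$ and $\gamma\neq1$, then $w\equiv0$ is the only solution of \eqref{eq.mf}.
\item[ii)] If $0<\gamma\leq K+1$, then $w\equiv0$ is the only solution for which $e^{nw}$ is $K$-balanced.
\item[iii)] Both upper bounds are optimal: for almost every $\gamma$ with $K+1<\gamma<\binom{n+K}{K}$, there is a non-constant solution for which $e^{nw}$ is $K$-balanced.
\end{itemize}
\end{thm}

\begin{thm}[Sharp Aubin-Onofri inequalities]\label{thm.ineq}
Let $K\geq1$ and let $w\in\cP$ satisfy $\int wP'w\,d\sigma<\infty$. If $e^{nw}$ is $K$-balanced, then
\begin{equation}\label{eq.ineq}
\log\int_Se^{n(w-w_0)}\,d\sigma\leq\frac{n}{2(K+1)}\int_SwP'w\,d\sigma,
\end{equation}
with equality only for constant $w$. With any smaller coefficient the inequality fails, even if a constant is added on the right.
\end{thm}

For $K=1$, an improvement of \eqref{eq.BFM} with lower order error terms appears in \cite{BFM}. On the circle, \eqref{eq.ineq} is an inequality of Widom \cite{Wi}. On $\Sph^2$, higher moment conditions were treated by Chang-Hang \cite{CH}, with an arbitrarily small loss in the coefficient and an additive constant.\\

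We adopt the strategy of Buzano-Nguyen \cite{BN1}: we prove the result for generalised normal solutions in Section \ref{sect.normal} and reduce the general case to this one by a singularity removal theorem in Section \ref{sect.removal}. In \cite{BN1}, the potential is then analysed through the spherical averages of its radial derivative. We average the complex radial derivative against the volume form of $\theta$ instead. The resulting identity turns out to be the equality case of a sharp inequality for holomorphic functions, which we prove first, in Section \ref{sect.hardy}. Section \ref{sect.balanced} contains the proof of Theorem \ref{thm.ineq} and of the optimality statements.

\section{An inequality in the Hardy space}\label{sect.hardy}

Let $H^2\subset L^2(\sigma)$ be the Hardy space, with inner product $(\cdot,\cdot)$ and norm $\|\cdot\|$. We recall from \cite{Ru} that the monomials are orthogonal, that
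\begin{equation}\label{eq.monomials}
\|z^\beta\|^2=\frac{(n-1)!\,\beta!}{(n-1+|\beta|)!},
\end{equation}
and that the orthogonal projection onto $\cH_k$ is given by
\begin{equation}\label{eq.proj}
f\mapsto f_k,\qquad f_k(z)=d_k\int_S\ip zy^kf(y)\,d\sigma(y).
\end{equation}
For a word $I=(i_1,\dots,i_\ell)$ of length $|I|=\ell\geq0$ in the letters $1,\dots,n$, we put $z^I=z_{i_1}\cdots z_{i_\ell}$. Let $M_I$ be multiplication by $z^I$ on $H^2$. We identify a probability density $\rho$ with the measure $d\rho=\rho\,d\sigma$ and set
\begin{equation}\label{eq.moments}
m_k=m_k(\rho):=\iint\ip xy^k\,d\rho(x)\,d\rho(y)=\sum_{|I|=k}\Big|\int_Sx^I\,d\rho\Big|^2\geq0.
\end{equation}
Thus $\rho$ is $K$-balanced if and only if $m_1=\dots=m_K=0$.

\begin{thm}\label{thm.hardy}
Let $K\geq0$ and let $F\in H^2$ with $\|F\|=1$ be such that $\rho=|F|^2$ is $K$-balanced. Then
\begin{equation}\label{eq.hardy}
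\sum_{k\geq1}k\|F_k\|^2\geq n(K+1)\sum_{k\geq1}m_k.
\end{equation}
If both sides are finite and equal, then $\rho=e^{nw^a}$ with $a=\int x\,d\rho$.
\end{thm}

On the circle and for $K=0$, this is an inequality of G\'erard-Grellier \cite{GG}. We need two lemmas. The first is closely related to Drury's inequality \cite{Dr}.

\begin{lemma}\label{lemma.bessel}
Let $\rho$ be a $K$-balanced probability density and let $c_J\in\CC$ for $|J|\leq K$. Then
\begin{equation*}
\int_S\Big|\sum_{|J|\leq K}c_Jx^J\Big|^2d\rho\leq\sum_{|J|\leq K}|c_J|^2.
\end{equation*}
Equality holds only if $c_J=0$ for all non-empty words $J$.
\end{lemma}

\begin{proof}
We use induction on $K$, the case $K=0$ being trivial. Sorting the words by their first letter, we write the polynomial as $q=c_\emptyset+\sum_ix_iq_i$, where $q_i=\sum_{|J|\leq K-1}c_{iJ}x^J$. As $\rho$ is $K$-balanced, $\int\sum_ix_iq_i\,d\rho=0$. Using $|x|=1$ and then the induction hypothesis, we find
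\begin{equation*}
\int|q|^2d\rho=|c_\emptyset|^2+\int\Big|\sum_ix_iq_i\Big|^2d\rho
\leq|c_\emptyset|^2+\sum_i\int|q_i|^2d\rho\leq\sum_{|J|\leq K}|c_J|^2.
\end{equation*}
In the case of equality, the induction hypothesis gives $c_J=0$ for $|J|\geq2$. Moreover, $|\sum_ic_ix_i|^2=\sum_i|c_i|^2$ for $\rho$-almost every $x$. Unless all $c_i$ vanish, this confines $x$ to a circle, which is a null set because $n\geq2$.
\end{proof}

\begin{lemma}\label{lemma.shift}
For every $F\in H^2$, we have
\begin{equation*}
\sum_{k\geq1}k\|F_k\|^2=n\sum_{|I|\geq1}\|M_I^*F\|^2.
\end{equation*}
\end{lemma}

\begin{proof}
Since $M_I^*$ maps different spaces $\cH_k$ to orthogonal spaces, we may assume $F\in\cH_k$ with $k\geq1$. By \eqref{eq.monomials}, $M_i^*F=(n+k-1)^{-1}\partial_iF$. Euler's identity then gives
\begin{equation*}
\sum_i\|M_i^*F\|^2=\sum_i(z_iM_i^*F,F)=\frac{k}{n+k-1}\|F\|^2=\frac{d_{k-1}}{d_k}\|F\|^2.
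\end{equation*}
By iteration, $\sum_{|I|=\ell}\|M_I^*F\|^2$ equals $\frac{d_{k-\ell}}{d_k}\|F\|^2$ for $\ell\leq k$, and it vanishes for $\ell>k$. The lemma follows from $d_0+\dots+d_{k-1}=\binom{n+k-1}{k-1}=\frac knd_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.hardy}]
By Lemma \ref{lemma.bessel}, the map $T\colon(c_J)_{|J|\leq K}\mapsto\sum c_Jz^JF$ is a contraction from a finite-dimensional $\ell^2$ space to $H^2$. Its adjoint is a contraction too, so
\begin{equation}\label{eq.bessel}
\|G\|^2\geq\|T^*G\|^2=\sum_{|J|\leq K}|(G,z^JF)|^2,\qquad G\in H^2.
\end{equation}
For $G=M_I^*F$, we have $(G,z^JF)=\int\overline{x^Ix^J}\,d\rho$. Summing over $I$ and using \eqref{eq.moments}, we obtain
\begin{equation*}
\sum_{|I|\geq1}\|M_I^*F\|^2\geq\sum_{\ell\geq1}\sum_{j=0}^Km_{\ell+j}=(K+1)\sum_{k\geq1}m_k,
\end{equation*}
where the last step uses $m_1=\dots=m_K=0$. Together with Lemma \ref{lemma.shift}, this is \eqref{eq.hardy}.\\

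If both sides are finite and equal, then \eqref{eq.bessel} is an equality for $G=M_i^*F$, $i=1,\dots,n$. As $1-TT^*\geq0$, this implies $G=Tc$ with $c=T^*G$ and $\|Tc\|=\|c\|$. By Lemma \ref{lemma.bessel}, $G$ is a multiple of $F$. Pairing with $F$ shows that $M_i^*F=\bar a_iF$, where $a=\int x\,d\rho\in B$. Hence $(z^\beta,F)=a^\beta(1,F)$ for all $\beta$. So $F$ is a multiple of the Szeg\H{o} kernel $(1-\ip za)^{-n}$, and $\rho=e^{nw^a}$.
\end{proof}

\section{Generalised normal contact forms}\label{sect.normal}

We begin with some notation. Every $w\in\cP$ has the pluriharmonic extension $w_0+2\re\sum_{k\geq1}w_k$ to $B$. Its value at $rx$ is the Poisson average of $w$ over the circle $\{e^{i\vartheta}x\}$, so $w(r\,\cdot)\to w$ in $L^1$ as $r\to1$. The energy of $w$ is understood as $\int wP'w\,d\sigma=2\sum_kkd_k\|w_k\|^2$.\\

We use from \cite[Section 5.1]{Ru} that $|1-\ip xy|^{1/2}$ is a metric on $S$ and that
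\begin{equation}\label{eq.balls}
C^{-1}\delta^n\leq\sigma\big(\{y:|1-\ip xy|<\delta\}\big)\leq C\delta^n,\qquad0<\delta\leq2.
\end{equation}
In particular, $|1-\ip x\cdot|^{-s}$ is integrable if and only if $s<n$. We also note that
\begin{equation}\label{eq.radial}
\tfrac12|1-\ip xy|\leq|1-r\ip xy|\leq2,\qquad0\leq r\leq1.
\end{equation}
For a finite signed measure $\mu$ on $S$, define
\begin{equation*}
h_\mu(z)=\int_S\log\frac1{1-\ip zy}\,d\mu(y),\qquad L_r\mu(x)=2\re h_\mu(rx),\qquad L=L_1.
\end{equation*}
By Minkowski's inequality, $L\mu\in L^s(\sigma)$ for all $s<\infty$ and $L_r\mu\to L\mu$ in $L^1$. Hence $L\mu\in\cP$. Expanding the logarithm and using \eqref{eq.proj}, we find
\begin{equation}\label{eq.green}
\int_SL\mu\;P'\phi\,d\sigma=\int_S\big(\phi-\phi(0)\big)\,d\mu
\end{equation}
for all holomorphic polynomials $\phi$. Consequently, every solution of \eqref{eq.mf} satisfies
\begin{equation}\label{eq.integral}
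w=\gamma L\rho+C,\qquad\rho=e^{nw},
\end{equation}
because $(w-\gamma L\rho)_k=0$ for all $k\geq1$. In the presence of a singular point we add a conical term, as in \cite[Definition 3.1]{BN1}. Normal contact forms on the first Heisenberg group were also studied by Wang-Yang \cite{WY}.

\begin{defn}[Generalised normal solutions]\label{def.normal}
Suppose that $V=\int e^{nw}d\sigma$ is finite. We call $e^w\theta_0$ a \emph{generalised normal solution} on $S\setminus\{p\}$ if, for some constant $C$,
\begin{equation*}
w=L(e^{nw}\sigma)+\alpha L\delta_p+C,\qquad\alpha=1-V.
\end{equation*}
\end{defn}

\begin{thm}\label{thm.normal}
If $e^w\theta_0$ is a generalised normal solution, then $\alpha=0$ and $w=w^a$ for some $a\in B$.
\end{thm}

The proof rests on three lemmas. The first one follows Brezis-Merle \cite{BM}.

\begin{lemma}\label{lemma.reg}
Let $\mu=f\sigma$ with $0\leq f\in L^1$.
\begin{itemize}
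\item[i)] We have $e^{L\mu}\in L^s$ for all $s<\infty$.
\item[ii)] If $f\in L^s$ for some $s>1$, then $L\mu$ is bounded.
\item[iii)] If $f$ is bounded near $x\in S$, then $h_\mu$ is $C^1$ near $x$ in $\overline B$ and can be differentiated under the integral.
\end{itemize}
\end{lemma}

\begin{proof}
Part ii) is H\"older's inequality. For i), split $f=f'+f''$ into non-negative parts, with $f'$ bounded and $\eps=\int f''d\sigma<n/(2s)$. Then $L(f'\sigma)$ is bounded, while Jensen's inequality gives
\begin{equation*}
\int_Se^{sL(f''\sigma)}d\sigma\leq\sup_y\int_S|1-\ip xy|^{-2s\eps}\,d\sigma(x)<\infty.
\end{equation*}
For iii), the gradient of the kernel is bounded by $C|1-\ip zy|^{-1}$. By \eqref{eq.balls} and \eqref{eq.radial}, these functions of $y$ are bounded in $L^{3/2}$, uniformly for $z\in\overline B$. The claim follows from Vitali's theorem.
\end{proof}

The second lemma is an identity of Kazdan-Warner type.

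\begin{lemma}\label{lemma.KW}
Let $\gamma>0$, $\alpha\in\RR$ and $p\in S$. If a probability density $\rho$ satisfies $\frac1n\log\rho=\gamma L\rho+\alpha L\delta_p+C$, then
\begin{equation}\label{eq.KW}
\alpha+(\gamma+\alpha-1)\int_S\re\ip xp\,d\rho(x)=0.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $p=(1,0,\dots,0)$. Since $L\rho\geq-\log4$, the function $|1-x_1|^{-2n\alpha}$ is integrable. Hence $\kappa:=2n\max\{\alpha,0\}<n$. Lemma \ref{lemma.reg} now shows in turn that $\rho\in L^s$ for some $s>1$, that $L\rho$ is bounded, and that
\begin{equation}\label{eq.rhobound}
\rho(x)\leq C|1-x_1|^{-\kappa},\qquad\rho\in C^1(S\setminus\{p\}).
\end{equation}
The real vector field $X(x)=p-x_1x$ is tangent to $S$, with $\divop_\sigma X=-2n\re x_1$. Differentiating in $x$, we get
\begin{equation}\label{eq.Xlog}
X\log|1-\ip xy|^{-2}=2\re x_1+2A(x,y),\qquad A(x,y):=\re\frac{\bar y_1-x_1}{1-\ip xy}.
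\end{equation}
Observe that $A(y,x)=-A(x,y)$ and $A(x,p)=1$. On $S\setminus\{p\}$ we therefore have
\begin{equation}\label{eq.div}
\divop_\sigma(\rho X)=2n\rho\Big((\gamma+\alpha-1)\re x_1+\alpha+\gamma\int_SA(x,y)\,d\rho(y)\Big).
\end{equation}

We claim that $\int|A(x,y)|\,d\rho(y)$ is bounded. Put $\delta=|1-x_1|$ and $\lambda(y)=|1-\ip xy|$. The triangle inequality gives $|1-y_1|\leq2\delta+2\lambda$, and thus $|A|\leq2+3\delta/\lambda$. This is at most $14$ where $\lambda\geq\delta/4$. Where $\lambda<\delta/4$, the triangle inequality gives $|1-y_1|\geq\delta/4$. So by \eqref{eq.rhobound} and \eqref{eq.balls},
\begin{equation*}
\int_{\{\lambda<\delta/4\}}\frac\delta\lambda\,d\rho\leq C\delta^{1-\kappa}\int_{\{\lambda<\delta/4\}}\frac{d\sigma}\lambda\leq C\delta^{n-\kappa}\leq C.
\end{equation*}
This proves the claim, and Fubini's theorem yields $\iint A\,d\rho\,d\rho=0$.\\

Finally, let $\eta_\eps=\eta(|1-x_1|/\eps)$, where $\eta$ is smooth, vanishes on $[0,1]$ and equals one on $[2,\infty)$. By \eqref{eq.Xlog} with $y=p$, the functions $X\eta_\eps$ are uniformly bounded. Their supports shrink to $p$, so $\int X\eta_\eps\,d\rho\to0$. Hence the integral of \eqref{eq.div} vanishes, which is \eqref{eq.KW}.
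\end{proof}

The third lemma is the rigidity statement. The parameter $r$ and the polynomial $q$ are included for use in Section \ref{sect.balanced}.

\begin{lemma}\label{lemma.rigid}
Let $K\geq0$, $0<\gamma\leq K+1$ and $0<r\leq1$. Let $\rho$ be a $K$-balanced probability density such that
\begin{equation*}
\log\rho=n\gamma L_r\rho+2\re q
\end{equation*}
for a holomorphic polynomial $q$ of degree at most $K$. Then $\rho=e^{nw^a}$ for some $a\in B$. If $K\geq1$ or $r<1$, then $\rho\equiv1$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma.reg}, $\rho$ is bounded and $h_\rho\in C^1(\overline B)$. The holomorphic function
\begin{equation*}
F(z)=\exp\big(n\gamma h_\rho(rz)+q(z)\big)
\end{equation*}
thus belongs to $C^1(\overline B)$, and $|F|^2=\rho$ on $S$. Let $Z=\sum z_j\partial_j$ be the complex radial derivative. As $Zq\in\cH_1\oplus\dots\oplus\cH_K$, we have $\int Zq\,d\rho=0$. Therefore
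\begin{equation}\label{eq.identity}
\sum_{k\geq1}k\|F_k\|^2=(ZF,F)=\int_S\frac{ZF}{F}\,d\rho
=n\gamma\iint\frac{r\ip xy}{1-r\ip xy}\,d\rho\,d\rho=n\gamma\sum_{k\geq1}r^km_k,
\end{equation}
and all terms are finite. For $r=1$, the last equality follows by letting $r\to1$, using \eqref{eq.radial} in the integral and $m_k\geq0$ in the sum.\\

Since $\gamma r^k\leq K+1$, comparing \eqref{eq.identity} with \eqref{eq.hardy} shows that equality holds in Theorem \ref{thm.hardy}. Hence $\rho=e^{nw^a}$ with $|a|^2=m_1$. If $K\geq1$, then $m_1=0$ by assumption. If $r<1$, the same comparison forces $m_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.normal}]
Lemma \ref{lemma.KW} applies to $\rho=e^{nw}/V$ with $\gamma=V$. As $\gamma+\alpha=1$, it gives $\alpha=0$ and so $V=1$. We conclude by Lemma \ref{lemma.rigid} with $K=0$ and $\gamma=r=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.sphere} and of Theorem \ref{thm.mf} i), ii)]
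In view of \eqref{eq.integral} and Example \ref{ex.bubble}, Theorem \ref{thm.sphere} and part ii) are the cases $K=0$ and $K\geq1$ of Lemma \ref{lemma.rigid} with $r=1$. If $\gamma\neq1$, then Lemma \ref{lemma.KW} with $\alpha=0$ and arbitrary $p$ shows that $e^{nw}$ is $1$-balanced. Thus i) follows from ii).
\end{proof}

\section{Removal of the singularity}\label{sect.removal}

Theorem \ref{thm.heis} follows from Theorem \ref{thm.normal} and the next result, which is a CR version of \cite[Theorem 4.1]{BN1}.

\begin{thm}\label{thm.removal}
A finite volume solution on $S\setminus\{p\}$ with non-negative Webster scalar curvature near $p$ is a generalised normal solution.
\end{thm}

The curvature assumption enters only through the following lemma, which does not use the equation.

\begin{lemma}\label{lemma.lower}
Let $w$ be pluriharmonic in $B$ and smooth on $\overline B\setminus\{p\}$, with $e^{nw}\in L^1(\sigma)$. If $e^w\theta_0$ has non-negative Webster scalar curvature near $p$, then $w\in\cP$ and $w\in L^s(\sigma)$ for all $s<\infty$.
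\end{lemma}

\begin{proof}
Let $\cD=\mathcal L+\frac{(n-1)^2}4$ be the conformal sub-Laplacian of $S$, where $\mathcal L$ is the non-negative sub-Laplacian. We use two standard facts \cite{JL,BFM}. The Webster curvature of $e^w\theta_0$ has the sign of $\cD u$, where $u=e^{(n-1)w/2}$. Moreover, $G_y=|1-\ip\cdot y|^{1-n}$ satisfies $\cD G_y=0$ away from $y$.\\

Choose a neighbourhood $U\subset S$ of $p$ with $-p\notin\overline U$ and $\cD u\geq0$ on $U\setminus\{p\}$. Take $c>0$ such that $u\geq cG_{-p}$ on $\partial U$. For $\eps>0$, the function $v=u-cG_{-p}+\eps G_p$ is positive on $\partial U$, tends to $+\infty$ at $p$, and satisfies $\cD v\geq0$. At a negative minimum we would have $\mathcal Lv\leq0$ and hence $\cD v<0$. Thus $v\geq0$, and letting $\eps\to0$ shows that $w$ is bounded from below on $S\setminus\{p\}$.\\

Together with $e^{nw}\in L^1$, this gives $w\in L^s$ for all $s<\infty$. For $x\in S\setminus\CC p$, the function $\zeta\mapsto w(\zeta x)$ is harmonic in the unit disc and continuous on its closure. So $w(rx)$ is the Poisson average of $w$ over $\{e^{i\vartheta}x\}$. It follows that $w(r\,\cdot)\to w$ in $L^1$, and therefore $w\in\cP$.
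\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.removal}]
Again let $p=(1,0,\dots,0)$. By Definition \ref{def.sing}, the left hand side of \eqref{eq.weak} depends only on a finite jet of $\phi$ at $p$. Hence there are constants $c_\beta\in\CC$ with
\begin{equation*}
\int_S\big(wP'\phi+\phi-\phi\,e^{nw}\big)\,d\sigma=\sum_{|\beta|<m}c_\beta\,\partial^\beta\phi(p)
\end{equation*}
for all holomorphic polynomials $\phi$. The choice $\phi=1$ shows that $c_0=1-V=\alpha$. We put
\begin{equation*}
\mu=e^{nw}\sigma+\alpha\delta_p,\qquad\psi=w-L\mu,
\end{equation*}
and have to prove that $\psi$ is constant. By Lemma \ref{lemma.lower}, $\psi\in\cP$ and $\psi\in L^s$ for all $s<\infty$. As $\mu(S)=1$, formula \eqref{eq.green} gives
\begin{equation*}
\int_S\psi\,P'\phi\,d\sigma=\sum_{0<|\beta|<m}c_\beta\,\partial^\beta\phi(p).
\end{equation*}
For $\phi(x)=\frac1k\ip xz^k$ with $z\in B$, the left hand side is $\overline{\psi_k(z)}$ by \eqref{eq.proj}. Summing over $k\geq1$, we obtain
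\begin{equation}\label{eq.psi}
\psi(z)=\psi_0+2\re\sum_{0<|\beta|<m}\bar c_\beta\,(|\beta|-1)!\,\frac{z^\beta}{(1-z_1)^{|\beta|}}
\end{equation}
in $B$, and hence almost everywhere on $S$.\\

The Heisenberg coordinates $\xi=(b,t)\in\CC^{n-1}\times\RR$ on $S\setminus\{p\}$ are defined by
\begin{equation*}
b=\frac{(x_2,\dots,x_n)}{1-x_1},\qquad|b|^2+it=1+\frac{2x_1}{1-x_1}.
\end{equation*}
By \eqref{eq.psi}, $\psi$ is a real polynomial in $\xi\in\RR^{2n-1}$. In these coordinates, $\sigma$ has a density proportional to $((1+|b|^2)^2+t^2)^{-n}$, which is at least $c(1+|\xi|)^{-4n}$. A non-constant polynomial satisfies $|\psi|\geq c|\xi|$ for all large $\xi$ in some open cone, so it cannot lie in $L^{4n}(\sigma)$. Thus $\psi$ is constant.
\end{proof}

\section{Balanced densities and the sharp inequalities}\label{sect.balanced}

We first prove the dual form of Theorem \ref{thm.ineq}. For a probability density $\rho$ and $0<r\leq1$, let
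\begin{equation*}
H(\rho)=\int_S\rho\log\rho\,d\sigma,\qquad\cE_r(\rho)=\frac12\int_SL_r\rho\,d\rho=\sum_{k\geq1}\frac{r^km_k}k.
\end{equation*}
For $r<1$, the kernel of $L_r$ is continuous and positive semi-definite. Hence
\begin{equation}\label{eq.psd}
\int_SL_r\rho\,d\tilde\rho\leq\cE_r(\rho)+\cE_r(\tilde\rho)
\end{equation}
for any two probability densities. By \eqref{eq.radial}, Fatou's lemma and dominated convergence, the series for $\cE_r$ and \eqref{eq.psd} remain valid for $r=1$.

\begin{thm}[Balanced logarithmic Hardy-Littlewood-Sobolev inequality]\label{thm.HLS}
Let $K\geq0$ and let $\rho$ be a $K$-balanced probability density with $H(\rho)<\infty$. Then
\begin{equation}\label{eq.HLS}
H(\rho)\geq n(K+1)\,\cE_1(\rho).
\end{equation}
If $K\geq1$, equality holds only for $\rho\equiv1$.
\end{thm}

The case $K=0$ is due to Branson-Fontana-Morpurgo \cite{BFM}.

\begin{proof}
Let $\gamma=K+1$ and consider $\mathcal F_r=H-n\gamma\cE_r$ on the set $\mathcal B$ of $K$-balanced probability densities with finite entropy $H$.\\

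We claim that a minimiser $\rho$ with $\mathcal F_r(\rho)$ finite satisfies the hypothesis of Lemma \ref{lemma.rigid}. Put $f=n\gamma L_r\rho$. This function is bounded from below, and $e^f\in L^s$ for all $s<\infty$ by Lemma \ref{lemma.reg}. For $\tilde\rho\in\mathcal B$, inequality \eqref{eq.psd} and minimality give
\begin{equation}\label{eq.linear}
H(\tilde\rho)-\int f\,d\tilde\rho\geq\mathcal F_r(\tilde\rho)-n\gamma\cE_r(\rho)
\geq\mathcal F_r(\rho)-n\gamma\cE_r(\rho)=H(\rho)-\int f\,d\rho.
\end{equation}
On $\cH_1\oplus\dots\oplus\cH_K$, the function $q\mapsto\int e^{f+2\re q}d\sigma$ dominates a multiple of the norm $\int|\re q|\,d\sigma$, so it attains its minimum. At the minimum, $e^{f+2\re q}$ is $K$-balanced. After adding a constant to $q$, we thus have $\rho_*:=e^{f+2\re q}\in\mathcal B$. For every $\tilde\rho\in\mathcal B$,
\begin{equation*}
H(\tilde\rho)-\int f\,d\tilde\rho=\int\log\frac{\tilde\rho}{\rho_*}\,d\tilde\rho+2\re q(0).
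\end{equation*}
By Jensen's inequality, this is minimal only for $\tilde\rho=\rho_*$. So \eqref{eq.linear} implies $\rho=\rho_*$, as claimed.\\

For $r<1$, the functional $\cE_r$ is bounded and weakly continuous. A minimising sequence for $\mathcal F_r$ therefore has bounded entropy, and a subsequence converges weakly in $L^1$. As $H$ is weakly lower semi-continuous, the limit is a minimiser in $\mathcal B$. By Lemma \ref{lemma.rigid} it equals $1$, so $\mathcal F_r\geq0$ on $\mathcal B$. Letting $r\to1$ proves \eqref{eq.HLS}. In the case of equality, $\rho$ minimises $\mathcal F_1$, and Lemma \ref{lemma.rigid} gives $\rho\equiv1$ if $K\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.ineq}]
We may assume $w_0=0$. Applying \eqref{eq.BFM} to $2w$ shows that $\rho=e^{nw}/\int e^{nw}d\sigma$ lies in $L^2$. By \eqref{eq.proj}, $\|\rho_k\|^2=(\rho_k,\rho)=d_km_k$. Hence
\begin{align*}
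\int_Sw\,d\rho\leq2\sum_{k\geq1}\|w_k\|\sqrt{d_km_k}
&\leq\sum_{k\geq1}\Big((K+1)\frac{m_k}k+\frac{kd_k}{K+1}\|w_k\|^2\Big)\\
&=(K+1)\cE_1(\rho)+\frac1{2(K+1)}\int_SwP'w\,d\sigma.
\end{align*}
Since $\log\int e^{nw}d\sigma=n\int w\,d\rho-H(\rho)$, Theorem \ref{thm.HLS} yields \eqref{eq.ineq} and its equality case.\\

For the optimality, let $Y$ be the Hilbert space of all $w\in\cP$ with $w_0=0$ and $\|w\|_Y^2:=\int wP'w\,d\sigma<\infty$ which are invariant under $x\mapsto e^{2\pi i/(K+1)}x$. By this invariance, $e^{nw}$ is $K$-balanced for every $w\in Y$. Define
\begin{equation*}
I_\gamma(w)=\frac12\|w\|_Y^2-\gamma\Phi(w),\qquad\Phi(w)=\frac1n\log\int_Se^{nw}d\sigma\geq0,
\end{equation*}
and consider $v_\eps=-\log|1-(1-\eps)x_1^{K+1}|^2\in Y$. As $\|z_1^k\|^2=1/d_k$, we have
\begin{equation*}
\tfrac12\|v_\eps\|_Y^2=(K+1)\sum_{j\geq1}\frac{(1-\eps)^{2j}}j\leq(K+1)\log\frac1\eps.
\end{equation*}
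Where $|1-x_1|<\eps$, we have $e^{nv_\eps}\geq((K+2)\eps)^{-2n}$. So $\Phi(v_\eps)\geq\log\frac1\eps-C$ by \eqref{eq.balls}, and therefore
\begin{equation}\label{eq.unbounded}
\lim_{\eps\to0}I_\gamma(v_\eps)=-\infty\qquad\text{for every }\gamma>K+1.
\end{equation}
This is the last assertion of the theorem.
\end{proof}

It remains to construct non-constant solutions, for which we follow Struwe-Tarantello \cite{ST}. We use the monotonicity trick in the form of \cite[Theorem 1.1]{Je}. It applies to $C^1$ functionals $I_\gamma=\frac12\|\cdot\|_Y^2-\gamma\Phi$ with $\Phi\geq0$, for $\gamma$ in an interval of positive numbers. Suppose that, for every such $\gamma$, the mountain pass level between two fixed points exceeds the values at both points. Then, for almost every $\gamma$, there is a bounded Palais-Smale sequence at this level.

\begin{proof}[Proof of Theorem \ref{thm.mf} iii)]
By \eqref{eq.BFM}, $e^{|w|}$ is bounded in each $L^s$ on bounded subsets of $Y$. Moreover, $Y$ embeds compactly into $L^2$, and thus into each $L^s$ with $s<\infty$. Hence $\Phi$ is smooth with compact derivative, and bounded Palais-Smale sequences of $I_\gamma$ have convergent subsequences.\\

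The Hessian of $I_\gamma$ at $0$ is $\|w\|_Y^2-n\gamma\int w^2d\sigma$. The lowest eigenvalue of $P'$ on $Y$ is $(K+1)d_{K+1}$, so the Hessian is positive definite for
\begin{equation*}
\gamma<\frac{(K+1)d_{K+1}}n=\binom{n+K}K.
\end{equation*}
This bound exceeds $K+1$, since $n\geq2$ and $K\geq1$. Fix $K+1<\gamma_1<\gamma_2<\binom{n+K}K$. For all $\gamma\in[\gamma_1,\gamma_2]$, we have $I_\gamma\geq I_{\gamma_2}\geq c>0$ on a small sphere around $0$. By \eqref{eq.unbounded}, $I_\gamma(v_\eps)\leq I_{\gamma_1}(v_\eps)<0$ for some $v_\eps$ outside this sphere. Thus, for almost every $\gamma\in[\gamma_1,\gamma_2]$, there is a critical point $w\in Y$ with $I_\gamma(w)>0$. In particular, $w\not\equiv0$.\\

We add a constant to $w$ such that $\int e^{nw}d\sigma=1$. Criticality then gives the weak form of \eqref{eq.mf} for $\phi\in\cH_k$ whenever $K+1$ divides $k$. For all other $k$, each term vanishes by invariance. So $w$ is a non-constant solution for which $e^{nw}$ is $K$-balanced.
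\end{proof}

\end{document}
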